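\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\P{{\mathbb P}}\def\E{{\mathbb E}}
\def\sB{{\mathcal B}}\def\sT{{\mathcal T}}\def\sP{{\mathcal P}}
\def\sE{{\mathcal E}}\def\sF{{\mathcal F}}\def\sA{{\mathcal A}}
\def\1{{\bf 1}}\def\eps{\varepsilon}\def\wt{\widetilde}\def\wh{\widehat}
\def\oY{\overline Y}\def\op{\overline p}\def\jj{\mathsf j}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks

\begin{document}

\title[Harmonic measure for censored stable processes]{Harmonic measure and heat kernel estimates for censored stable processes in sets with uniformly rectifiable boundary}
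\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study symmetric jump processes of order $\alpha\in(1,2)$ in an open set $D\subset\R^d$, stopped when they reach the boundary. The basic example is the censored stable process, generated by the regional fractional Laplacian. We prove that the harmonic measure is an $A_\infty$ weight with respect to surface measure whenever $D$ has interior corkscrews and a uniformly rectifiable boundary. This is a non-local counterpart of the theorems of Dahlberg and David--Jerison. Unlike those theorems, it needs no connectivity. The coefficients may vary, subject to a Carleson condition. It follows that the heat kernel decays like $\dist(x,\partial D)^{\alpha-1}$ at almost every boundary point, and we give two-sided estimates in terms of an $A_\infty$ weight. We also prove absolute continuity of harmonic measure for a class of jump kernels decaying at a Lipschitz boundary.
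\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction and background}
Let $D\subset\R^d$ be open, let $\delta(x)$ be the distance from $x$ to $\partial D$, and consider the form
\begin{equation}\label{e:form}
\sE(u,v)=\frac12\iint_{D\times D}(u(x)-u(y))(v(x)-v(y))J(x,y)\,dxdy,\qquad J(x,y)=\frac{\sB(x,y)}{|x-y|^{d+\alpha}}.
\end{equation}
Under mild assumptions it defines a conservative process $\oY$ on $\overline D$, which reaches $\partial D$ when $\alpha>1$. Let $Y$ be $\oY$ killed at that moment. For constant $\sB$ this is the censored stable process of Bogdan, Burdzy and Chen \cite{BBC}.

Cho, Kim, Song and Vondra\v cek \cite{CKSV25} estimated the heat kernels $\op$ of $\oY$ and $p$ of $Y$ for a large class of functions $\sB$, which may vanish at the boundary. Their result for $\op$ concerns Lipschitz sets. Their result for $p$ requires a $C^{1,1}$ set, and in the absence of a killing potential it reads
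\begin{equation}\label{e:smooth}
p(t,x,y)\asymp\Big(1\wedge\frac{\delta(x)}{t^{1/\alpha}}\Big)^{\alpha-1}\Big(1\wedge\frac{\delta(y)}{t^{1/\alpha}}\Big)^{\alpha-1}\op(t,x,y),\qquad t\le T.
\end{equation}
For censored processes, \eqref{e:smooth} and the matching Green function estimate go back to \cite{CKS,CKim}. Explicit rates of this kind are now known in $C^{1,\eta}$ and $C^{1,{\rm Dini}}$ sets for several classes of kernels \cite{CKSV26,CS}.

A uniform rate cannot be expected near corners. What is available in rough sets are boundary Harnack principles \cite{CC,Gu} and factorizations of Dirichlet heat kernels into survival probabilities \cite{BGR,CKSV20,CS}. These results do not determine the rate of decay at any boundary point. We ask what remains of \eqref{e:smooth} in a Lipschitz set, or in a rougher one.

This is a question about harmonic measure, the law of the point at which $\oY$ reaches $\partial D$. For Brownian motion in a Lipschitz domain it was answered by Dahlberg \cite{Da}: harmonic measure is an $A_\infty$ weight with respect to surface measure. David and Jerison \cite{DJ} and Semmes \cite{Se} extended this to chord-arc domains, and Kenig and Pipher \cite{KP} to coefficients satisfying a Carleson condition. Uniform rectifiability of the boundary is not enough for Brownian motion \cite{BJ}. A quantitative connectivity condition must be added \cite{AHMMT}.

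The classical proofs use a Rellich identity or a comparison with Lipschitz subdomains. Neither is at hand for \eqref{e:form}, because the operator changes with the domain. To our knowledge, absolute continuity of the harmonic measure of the censored stable process has not been established even in Lipschitz domains. We prove the $A_\infty$ property for uniformly rectifiable boundaries, with no connectivity assumption.

\subsection{Uniformly elliptic case}
Throughout, $d\ge2$, $n=d-1$ and $\alpha\in(1,2)$. We write $E=\partial D$, $\sigma=\mathcal H^n|_E$ and $\Delta(\xi,r)=E\cap B(\xi,r)$. The geometric assumption is the following.

\medskip\noindent{\bf (D)} There is $c_0\in(0,1)$ such that for all $\xi\in E$ and $0<r<\diam E$:
\begin{itemize}
\item $c_0r^n\le\sigma(\Delta(\xi,r))\le c_0^{-1}r^n$;
\item the image of a ball of radius $r$ in $\R^n$ under some $c_0^{-1}$-Lipschitz map meets $\Delta(\xi,r)$ in a set of measure at least $c_0r^n$;
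\item $D\cap B(\xi,r)$ contains a ball $B(A_r(\xi),c_0r)$.
\end{itemize}

\smallskip
The first two properties say that $E$ is uniformly rectifiable \cite{DS}, and the third is the interior corkscrew condition. Bounded Lipschitz sets and chord-arc domains satisfy {\bf (D)}. So does the complement of any uniformly rectifiable set of dimension $n$.

Our assumption on the coefficient is modelled on \cite{KP}.

\medskip\noindent{\bf (C)} $\sB(x,y)=a(x,y,\frac{x-y}{|x-y|})$, where $a:D\times D\times S^{d-1}\to[\Lambda^{-1},\Lambda]$ is Borel, symmetric in its first two variables, and even and $\Lambda$-Lipschitz in the third. For every $M>1$ the function
\[
\osc_M(\xi,s)=\sup\big\{|a(x,y,e)-a(x',y,e)|:\ x,x'\in D\cap B(\xi,s),\ \delta(x)\wedge\delta(x')>s/M\big\},
\]
where $y$ and $e$ are arbitrary, satisfies
\[
\int_0^r\int_{\Delta(\xi_0,r)}\osc_M(\xi,s)^2\,\sigma(d\xi)\frac{ds}s\le C_Mr^n,\qquad \xi_0\in E,\ 0<r<\diam E.
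\]

Constants satisfy {\bf (C)}. In a bounded set the Carleson bound holds if $a$ has a square-Dini modulus of continuity, but {\bf (C)} does not require $a$ to be continuous.

Under {\bf (D)} we have $|E|=0$, and $|D\cap B(x,r)|\asymp r^d$ for $x\in\overline D$ and $r\le\diam D$. Hence \eqref{e:form}, with domain $\sF=\{u\in L^2(D):\sE(u,u)<\infty\}$, defines a Feller process $\oY$ on $\overline D$ \cite{CK}. Put
\[
\zeta=\inf\{t\ge0:\oY_t\in E\},\qquad \omega^x(F)=\P_x(\zeta<\infty,\ \oY_\zeta\in F).
\]
Our main result is the following.

\begin{thm}\label{t:main}
Suppose that {\bf (D)} and {\bf (C)} hold. Then $\omega^x$ and $\sigma$ are mutually absolutely continuous for every $x\in D$. Moreover, there are $C\ge1$ and $\theta\in(0,1)$ such that, whenever $\xi\in E$, $0<r<\diam E$ and $\delta(x)\ge r$, the set $\Delta=\Delta(\xi,r)$ satisfies $\omega^x(\Delta(\xi,2r))\le C\omega^x(\Delta)$ and
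\begin{equation}\label{e:Ainfty}
C^{-1}\Big(\frac{\sigma(F)}{\sigma(\Delta)}\Big)^{1/\theta}\le\frac{\omega^x(F)}{\omega^x(\Delta)}\le C\Big(\frac{\sigma(F)}{\sigma(\Delta)}\Big)^{\theta}\qquad\text{for all Borel }F\subset\Delta.
\end{equation}
The constants depend only on $d$, $\alpha$ and the constants in {\bf (D)} and {\bf (C)}.
\end{thm}

When $D=\R^d\setminus E$ and $\sB$ is constant, $\oY$ is the isotropic stable process. In this case the theorem is a statement in classical Riesz potential theory. Its analogue for $\alpha=2$ is false, by \cite{BJ}.

\begin{corollary}\label{c:Riesz}
Let $E\subset\R^d$ be a compact uniformly rectifiable set of dimension $d-1$. Then the equilibrium measure of $E$ for the kernel $|x-y|^{\alpha-d}$ is doubling and satisfies \eqref{e:Ainfty}. In particular, it is mutually absolutely continuous with $\sigma$.
\end{corollary}

We return to \eqref{e:smooth}. Let $D$ be bounded, fix $x_0\in D$, and let $k=d\omega^{x_0}/d\sigma$. For $s\ge\delta(x)$, let $k(x,s)$ be the $\sigma$-average of $k$ over $E\cap B(x,2s)$. Define
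\[
\Theta_t(x)=\Big(1\wedge\frac{\delta(x)}{t^{1/\alpha}}\Big)^{\alpha-1}\frac{k(x,\delta(x))}{k(x,\delta(x)\vee t^{1/\alpha})}.
\]

\begin{thm}\label{t:heat}
Suppose that $D$ is bounded and that {\bf (D)} and {\bf (C)} hold. Let $T>0$, and let $\lambda_1$ be the bottom of the spectrum associated with $Y$. Then $k$ is an $A_\infty$ weight and, for $x,y\in D$,
\[
p(t,x,y)\asymp
\begin{cases}
\Theta_t(x)\Theta_t(y)\Big(t^{-d/\alpha}\wedge\dfrac t{|x-y|^{d+\alpha}}\Big),&t\le T,\\[6pt]
e^{-\lambda_1t}\,\Theta_T(x)\Theta_T(y),&t\ge T.
\end{cases}
\]
For $\sigma$-almost every $\xi\in E$ and all $t>0$, $y\in D$, the ratio $p(t,x,y)/\delta(x)^{\alpha-1}$ stays between two positive constants as $x\to\xi$ non-tangentially.
\end{thm}

Thus the exponent in \eqref{e:smooth} survives, and the roughness of the boundary enters only through an $A_\infty$ weight. The factorized form of the estimate is not new in itself. The new information is the identification of the factors.

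\subsection{Kernels decaying at the boundary}
The main estimate does not use uniform ellipticity up to the boundary. To illustrate this, let $\beta_1,\beta_2\ge0$ and
\begin{equation}\label{e:decay}
\sB(x,y)=\Big(\frac{\rho(x)\wedge\rho(y)}{|x-y|}\wedge1\Big)^{\beta_1}\Big(\frac{\rho(x)\vee\rho(y)}{|x-y|}\wedge1\Big)^{\beta_2},
\end{equation}
where $\rho\asymp\delta$. These are the power-type kernels of \cite{CKSV25}, and $\oY$ is the conservative process constructed in \cite{CKSV24}.

\begin{thm}\label{t:decay}
Let $\sB$ be given by \eqref{e:decay}. Suppose that either
\begin{enumerate}
\item[(a)] $D\subset\R^2$ is a bounded Lipschitz open set and $\rho=\delta$, or
\item[(b)] $D\subset\R^d$ is the region above a Lipschitz graph and $\rho$ is the regularized distance defined after \eqref{e:Phi}.
\end{enumerate}
Then $\omega^x$ and $\sigma$ are mutually absolutely continuous for every $x\in D$.
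\end{thm}

We do not prove doubling or the full $A_\infty$ property for \eqref{e:decay}. We also leave open whether uniform rectifiability is necessary in Theorem \ref{t:main}, and what happens with a critical killing potential.

\subsection{Organization of the paper and roadmap of the proofs}
Section \ref{s:prelim} collects estimates that do not use rectifiability. One of them is an inequality for $w=\log u$, with $u$ positive and harmonic. It bounds a weighted energy of $w$ by $\sE(h,w)$, for any test function $h\ge0$.

Section \ref{s:flat} contains the main estimate. For a flat boundary, $|z_d|^{\alpha-1}$ is harmonic and sends a constant flux through the boundary. We take $h$ to be a slowly varying multiple of this function, normalized to have unit flux. Then $\sE(h,w)$ is, up to an error, the value of $w$ at the top of a sawtooth region minus its average along the bottom. Expanding $w$ along the dyadic tree shows that the error is controlled by the square root of the weighted energy, so it can be absorbed. The result is a reverse Jensen inequality.

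In Section \ref{s:lb} we transfer this inequality to $D$ by a corona decomposition. Jumps across the boundary take the place of connectivity. The theorems are proved in Section \ref{s:proofs}, and two integral estimates are postponed to Section \ref{s:aux}.

Several ideas come from the local theory. Testing with $h/u$ is Moser's device; see \cite{DKP} for a non-local version. Normalizing the flux and integrating by parts against a Carleson error follows \cite{KP}. Logarithms of positive solutions are compared with the distance to the boundary in \cite{DLM,FLM}. Uniform rectifiability without connectivity also suffices for the degenerate local operators associated with boundaries of higher codimension \cite{DM,Fe}. The induction in Proposition \ref{p:prop} is of the type introduced in \cite{LM}.

We write $z=(\wt z,z_d)\in\R^n\times\R$. The notation $f\lesssim g$ means $f\le Cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$. In a double integral, $[f]$ stands for $f(z)-f(z')$, where $z,z'$ are the two variables of integration.

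\section{Preliminary results}\label{s:prelim}

Assume {\bf (D)} and {\bf (C)}. By \cite{CK} and scaling, $\oY$ is conservative and has a continuous density with
\begin{equation}\label{e:CK}
\op(t,x,y)\asymp t^{-d/\alpha}\wedge\frac t{|x-y|^{d+\alpha}},\qquad t\lesssim(\diam D)^\alpha.
\end{equation}
Let $\tau_V$ denote the exit time from $V$. Then
\begin{equation}\label{e:exit}
\P_x(\tau_{B(x,r)}\le t)\lesssim tr^{-\alpha},
\end{equation}
and $\E_x\tau_{B(x,r)}\asymp r^\alpha$ when $r/\diam D$ is small enough.

Bounded harmonic functions are continuous and satisfy the Harnack inequality \cite{CK}. By the L\'evy system, the process jumps between two balls of comparable size and distance with probability bounded below. This gives the following form of the Harnack inequality. If $u\ge0$ is bounded and harmonic in $B(x,r)\cup B(y,r)\subset D$, and $|x-y|\le Kr$, then
\begin{equation}\label{e:Harnack}
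u(x)\le C_Ku(y).
\end{equation}
A bounded function $u$ that is harmonic in $D$ is locally in $\sF$, and $\sE(u,\varphi)=0$ for all $\varphi\in\sF\cap C_c(D)$ \cite{Ch}.

\begin{lemma}\label{l:hit}
There are $K_0,c>0$ such that $\omega^x(\Delta(\xi,K_0r))\ge c$ and $\P_x(\zeta\le(10r)^\alpha)\ge c$ for all $\xi\in E$, $r<\diam E$ and $x\in D\cap B(\xi,r)$.
\end{lemma}
\begin{proof}
Let $t=(10r)^\alpha$, and for $\eps<r$ let $E_\eps=\{z\in\overline D:\dist(z,\Delta(\xi,r))\le\eps\}$. By {\bf (D)}, $|E_\eps|\asymp\eps r^n$ and $|E_\eps\cap B(z,s)|\lesssim\eps s^n$ for all $z$ and $s$. Put $v(z)=\int_0^t\P_z(\oY_s\in E_\eps)\,ds$. Since $\alpha>1$, \eqref{e:CK} gives
\[
\sup v\lesssim\sup_z\int_{E_\eps}|z-y|^{\alpha-d}dy\lesssim\eps r^{\alpha-1},\qquad v(x)\gtrsim\eps r^{\alpha-1}.
\]
By the strong Markov property, $E_\eps$ is hit by time $t$ with $\P_x$-probability at least $v(x)/\sup v\gtrsim1$. Letting $\eps\downarrow0$ and using quasi-left continuity, we get $\P_x(\zeta\le t)\gtrsim1$. By \eqref{e:exit}, $\P_x(\tau_{B(\xi,K_0r)}\le t)\lesssim K_0^{-\alpha}$. Choose $K_0$ large.
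\end{proof}

Let $Gf(x)=\E_x\int_0^\zeta f(\oY_s)\,ds$. Its kernel is at most $C|x-y|^{\alpha-d}$. For unbounded $D$ this follows by integrating \eqref{e:CK}. For bounded $D$ we use in addition that $\zeta/(\diam D)^\alpha$ has uniform exponential tails, by Lemma \ref{l:hit}.

\begin{lemma}\label{l:CFMS}
Let $\xi\in E$, $r<\diam E$ and $\delta(x)\ge r$. Let $\pi$ be the $\P_x$-probability of hitting $B_1=\overline B(A_r(\xi),c_0r/4)$ before $\zeta$, and let $B_2=B(A_r(\xi),c_0r/2)$. Then $\pi>0$,
\[
\omega^x(\Delta(\xi,2r))\lesssim\pi\qquad\text{and}\qquad G\1_{B_2}(x)\asymp r^\alpha\pi.
\]
\end{lemma}
\begin{proof}
Let $t=r^\alpha$ and $q(z)=(1+|z-\xi|/r)^{-d-\alpha}$. Let $S$ be the minimum of $\zeta$ and the hitting time of $B_1$. Since $\int_{B_1}J(z,y)\,dy\gtrsim q(z)/t$, the L\'evy system gives
\[
\pi\gtrsim t^{-1}\E_x\int_0^Sq(\oY_s)\,ds\gtrsim q(x).
\]
The last step holds because $S\ge\tau_{B(x,c_0r/2)}$. The bound on the kernel of $G$ gives $\sup Gq\lesssim t$. The strong Markov property at $S$ therefore yields
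\begin{equation}\label{e:Gq}
Gq(x)\lesssim t\pi.
\end{equation}
This gives $G\1_{B_2}(x)\lesssim t\pi$. The reverse bound holds because, after hitting $B_1$, the process stays in $B_2$ for a mean time $\gtrsim t$.

Next let $f(z)=\P_z(\zeta\le t,\ \oY_\zeta\in\Delta(\xi,2r))$. By the strong Markov property and \eqref{e:CK},
\[
f(z)\lesssim\P_z(\oY_{2t}\in B(\xi,3r))\lesssim q(z).
\]
On the event $\{t<\zeta<\infty\}$, the set of $s<\zeta$ with $\zeta-s\le t$ has length $t$. Hence $\omega^x(\Delta(\xi,2r))\le f(x)+t^{-1}Gf(x)$, which is $\lesssim\pi$ by \eqref{e:Gq}.
\end{proof}

\begin{lemma}\label{l:log}
Let $u$ be harmonic in $D$ and bounded between two positive constants, and let $w=\log u$. Let $h\ge0$ be Lipschitz and vanish outside a Borel set $V$ whose closure is a compact subset of $D$. Then
\begin{align}
\iint_{V\times V}(h(x)\wedge h(y))[w]^2J&\le\iint_{V\times V}[h][w]J+2\iint_{V\times(D\setminus V)}h(x)J,\label{e:log1}\\
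\iint_{\{h=1\}\times\{h=1\}}[w]^2J&\le\iint_{D\times D}[h]^2J.\label{e:log2}
\end{align}
\end{lemma}
\begin{proof}
Put $s=w(y)-w(x)$ and $\Psi(s)=e^s-1-s\ge0$. Then
\[
[u][h/u]=h(x)(1-e^s)+h(y)(1-e^{-s})=[h][w]-h(x)\Psi(s)-h(y)\Psi(-s).
\]
Since $\Psi(s)+\Psi(-s)\ge s^2$, this is at most $[h][w]-(h(x)\wedge h(y))[w]^2$. If $y\notin V$, it is at most $h(x)$. So \eqref{e:log1} follows from $\sE(u,h/u)=0$.

Similarly, \eqref{e:log2} follows from $\sE(u,h^2/u)=0$, the identity
\[
[u][h^2/u]=[h]^2-\big(h(x)e^{s/2}-h(y)e^{-s/2}\big)^2,
\]
and the inequality $|e^{s/2}-e^{-s/2}|\ge|s|$.
\end{proof}

\section{Results related to a flat boundary}\label{s:flat}

In this section $\Omega$ is either $\{z_d>0\}$ or $\{z_d\ne0\}$. For a half-open dyadic cube $Q\subset\R^n$ of side $\ell=\ell(Q)$, let $\wh Q$ be its parent and set
\begin{gather*}
T_Q=\{z\in\Omega:\wt z\in Q,\ |z_d|<\ell\},\qquad W_Q=\{z\in T_Q:|z_d|\ge\ell/2\},\\
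W_Q^*=\{z\in\Omega:\dist(\wt z,Q)\le100d\,\ell,\ \ \ell/(100d)\le|z_d|\le100d\,\ell\}.
\end{gather*}
The sets $W_Q$ partition $\Omega$. We also put
\[
H(z)=|z_d|^{\alpha-1},\qquad m(z,z')=|z_d|\wedge|z_d'|,\qquad N(z,z')=m^{\alpha-2}|z-z'|^{1-d-\alpha}.
\]
Note that $|[H]|\,|z-z'|^{-d-\alpha}\le N$. We fix a constant $C_1\ge1$, on which implicit constants may depend.

\subsection{Model kernels}

\begin{defn}\rm
A \emph{model kernel} is a symmetric Borel function $K\ge0$ on $\Omega\times\Omega$ with the following properties:
\begin{itemize}
\item $K$ is invariant under horizontal translations;
\item $K(\tau z,\tau z')=|\tau|^{-d-\alpha}K(z,z')$ for every real $\tau$ with $\tau\Omega=\Omega$;
\item $K\le C_1|z-z'|^{-d-\alpha}$ everywhere, and $K\ge C_1^{-1}|z-z'|^{-d-\alpha}$ when $|z-z'|\le m$.
\end{itemize}
\end{defn}

For a function $\jj$ on $\Omega\times\Omega$, write $\langle\jj,f\rangle=\iint_{\Omega\times\Omega}\jj\,[f]$.

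\begin{lemma}\label{l:model}
To each model kernel $K$ there corresponds a number $\phi(K)\asymp1$ such that:
\begin{enumerate}
\item[(i)] $\langle[H]K,\1_{T_Q}\rangle=-\phi(K)|Q|$ for every $Q$;
\item[(ii)] $\langle[H]K,f\rangle=0$ if $f$ is bounded, has compact support in $\Omega$, and $\iint N|[f]|<\infty$;
\item[(iii)] $|\phi(K)-\phi(K')|\lesssim\sup|K-K'|\,|z-z'|^{d+\alpha}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $s,s'$ in the projection of $\Omega$ onto the last coordinate, let
\[
g(s,s')=\big(|s'|^{\alpha-1}-|s|^{\alpha-1}\big)\int_{\R^n}K((0,s),(\wt y,s'))\,d\wt y.
\]
This function is antisymmetric and homogeneous of degree $-2$. The integral in it is $\lesssim|s-s'|^{-1-\alpha}$. If $f$ is integrable and $\iint N|[f]|<\infty$, then translation invariance and Fubini's theorem give
\begin{equation}\label{e:1D}
\langle[H]K,f\rangle=-\iint g(s,s')\big(\bar f(s)-\bar f(s')\big)\,dsds',\qquad\bar f(s)=\int f(\wt z,s)\,d\wt z,
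\end{equation}
with absolute convergence. By Lemma \ref{l:aux}(i), this applies to $f=\1_{T_Q}$.

By homogeneity, $\phi(K):=2\iint_{|s|<t<|s'|}g$ does not depend on $t$. This proves (i). The integrand is non-negative, so the bounds on $K$ and Lemma \ref{l:aux}(i) give $\phi(K)\asymp1$ and (iii).

For (ii), let $g_\eps=g\,\1_{\{|\log|s/s'||>\eps\}}$. The integral $\int g_\eps(s,s')\,ds'$ converges absolutely, and by homogeneity it equals $c_\eps/|s|$. By antisymmetry and then homogeneity,
\[
\int_{1<|s|<2}\frac{c_\eps}{|s|}\,ds=\iint_{|s|<2<|s'|}g_\eps-\iint_{|s|<1<|s'|}g_\eps=0.
\]
Hence $c_\eps=0$, and the right side of \eqref{e:1D} vanishes when $g$ is replaced by $g_\eps$. Let $\eps\to0$.
\end{proof}

\subsection{Trees}
A \emph{tree} with top $Q_0$ is a finite family $\sT$ of dyadic subcubes of $Q_0$ that contains $Q_0$ and the parent of each of its other members. Put
\[
U=\bigcup_{Q\in\sT}W_Q,\qquad\partial\sT=\{Q\in\sT:W_Q^*\not\subset U\}.
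\]
Let $V_Q=W_Q\cup W_{\wh Q}$ for $Q\neq Q_0$, and $V_{Q_0}=W_{Q_0}$. Let $Q^\circ$ be $Q$ with its children in $\sT$ removed. The sets $Q^\circ$, $Q\in\sT$, partition $Q_0$.

For $z\in T_{Q_0}$, let $Q(z)$ be the smallest $Q\in\sT$ with $z\in T_Q$. For other $z\in\Omega$, let $Q(z)=Q_0$. Then
\begin{equation}\label{e:outside}
Q(z)\in\partial\sT\qquad\text{for }z\in\Omega\setminus U.
\end{equation}
Let $\sP(z,z')$ be the path in $\sT$ from $Q(z)$ to $Q(z')$, endpoints included. For non-negative numbers $(b_Q)_{Q\in\sT}$, put
\[
S_b(z,z')=\sum_{Q\in\sP(z,z')}b_Q,\qquad\|b\|^2=\sum_{Q\in\sT}b_Q^2|Q|.
\]
A set \emph{separates} a pair of points if it contains exactly one of them. Let $X$ be the set of pairs separated by some $T_Q$ or $W_Q$ with $Q\in\sT$.

\begin{lemma}\label{l:tree}
{\rm(i)} $\displaystyle\iint_{U\times(\Omega\setminus U)}N+\sum_{Q\in\partial\sT}|Q|\lesssim|Q_0|$.

{\rm(ii)} $\displaystyle\iint_XN\,S_b^2\lesssim\|b\|^2$.
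\end{lemma}
\begin{proof}
(i) The set $\Omega\setminus U$ is the union of $\Omega\setminus T_{Q_0}$ and the boxes $T_P$, where $P$ runs over the maximal dyadic subcubes of $Q_0$ not in $\sT$. These cubes are disjoint, so Lemma \ref{l:aux}(i) bounds the integral.

If $Q\in\partial\sT$, then $W_Q^*$ meets some $W_P$ with $P\notin\sT$, and $\iint_{W_Q\times W_P}N\gtrsim|Q|$. So the sum is bounded by a multiple of the integral.

(ii) Fix $\eps\in(0,\alpha-1)$ and let $(z,z')\in X$. The path $\sP(z,z')$ contains at most two cubes of each size, and all of them have side at least $m(z,z')$. By the Cauchy--Schwarz inequality,
\[
S_b^2\lesssim m^{-\eps}\sum_{P\in\sP(z,z')}b_P^2\,\ell(P)^\eps.
\]
If $P\in\sP(z,z')$, then the pair is separated by $T_P$ or by $T_{P'}$ for one of the $2^n$ children $P'$ of $P$. By Lemma \ref{l:aux}(i), the integral of $Nm^{-\eps}$ over such pairs is $\lesssim\ell(P)^{n-\eps}$. Now sum over $P$.
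\end{proof}

\subsection{A reverse Jensen inequality}
For a function $w$ on $U$, let $c_Q$ be its average over $W_Q$, and define $o_Q\ge0$ by
\[
o_Q^2=\ell(Q)^{\alpha-d}\iint_{V_Q\times V_Q}\frac{[w]^2}{|z-z'|^{d+\alpha}}.
\]

\begin{prop}\label{p:key}
Let $J\ge0$ be a symmetric kernel on $U\times U$ and let $w$ be a bounded function on $U$. Assume the following.
\begin{enumerate}
\item[(a)] $J\le C_1|z-z'|^{-d-\alpha}$, and $J\ge C_1^{-1}|z-z'|^{-d-\alpha}$ on each $V_Q\times V_Q$.
\item[(b)] There are model kernels $K_Q$ and numbers $\gamma_Q\ge0$, $Q\in\sT$, such that $\|\gamma\|^2\le C_1|Q_0|$ and
\begin{align*}
|K_P-K_Q|&\le\gamma_Q\,|z-z'|^{-d-\alpha}&&\text{if }P,Q\in\sT\text{ and }W_P\subset W_Q^*,\\
|J-K_Q|&\le S_\gamma\,|z-z'|^{-d-\alpha}&&\text{if }z,z'\in U\text{ and }Q\in\sP(z,z').
\end{align*}
\item[(c)] $o_Q\le C_1$ for all $Q\in\sT$, and for every Lipschitz $h\ge0$ vanishing outside $U$,
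\[
\iint_{U\times U}(h(z)\wedge h(z'))[w]^2J\le\iint_{U\times U}[h][w]J+C_1\iint_{U\times(\Omega\setminus U)}\frac{h(z)}{|z-z'|^{d+\alpha}}.
\]
\end{enumerate}
Then, with $C=C(d,\alpha,C_1)$,
\begin{equation}\label{e:Jensen}
c_{Q_0}\ge\sum_{Q\in\sT}\frac{|Q^\circ|}{|Q_0|}\,c_Q-C.
\end{equation}
\end{prop}
\begin{proof}
By scaling we may assume $|Q_0|=1$.

\smallskip\noindent{\bf Step 1: the test function.}
Let $(\chi_Q)$, indexed by all dyadic cubes, be a Lipschitz partition of unity on $\Omega$. We take $\chi_Q$ positive on $W_Q$, supported in the $\ell(Q)/10$-neighborhood of $W_Q$, and with $|\nabla\chi_Q|\lesssim1/\ell(Q)$. Put
\[
\lambda_Q=\frac1{\phi(K_Q)},\qquad\lambda=\sum_{Q\in\sT:\ {\rm supp}\,\chi_Q\subset U}\lambda_Q\chi_Q,\qquad h=\lambda H,\qquad b_Q=\gamma_Q+\1_{\partial\sT}(Q).
\]
By (b) and Lemma \ref{l:tree}(i), $\|b\|\lesssim1$.

Suppose $Q\in\sT\setminus\partial\sT$. Every $\chi_P$ that is not identically zero on the $\ell(Q)/10$-neighborhood of $V_Q$ is supported in $W_Q^*\subset U$. So all these $\chi_P$ occur in $\lambda$, and $\lambda\asymp1$ on that neighborhood. Lemma \ref{l:model}(iii) and (b) now give
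\begin{equation}\label{e:lambda}
|\lambda-\lambda_Q|+\ell(Q)|\nabla\lambda|\lesssim b_Q\qquad\text{on the $\ell(Q)/10$-neighborhood of $V_Q$}.
\end{equation}
For $Q\in\partial\sT$, \eqref{e:lambda} holds trivially because $b_Q\ge1$.

\smallskip\noindent{\bf Step 2: comparison with the models.}
Define $\jj=[h]J\1_{U\times U}$ and $\jj_Q=\lambda_Q[H]K_Q$. We claim that
\begin{equation}\label{e:compare}
|\jj-\jj_Q|\lesssim N\,S_b\qquad\text{for all }z,z'\in\Omega\text{ and }Q\in\sP(z,z').
\end{equation}
If one of the points is outside $U$, then $\jj=0$, $|\jj_Q|\lesssim N$, and $S_b\ge1$ by \eqref{e:outside}. So let $z,z'\in U$. Then
\[
\jj-\jj_Q=[(\lambda-\lambda_Q)H]\,J+\lambda_Q[H](J-K_Q),
\]
and (b) handles the last term. For the first term, summing along the path gives $|\lambda_{Q(z)}-\lambda_Q|+|\lambda_{Q(z')}-\lambda_Q|\lesssim S_b$. There are two cases.
\begin{itemize}
\item If $|z-z'|<|z_d|/10$, then \eqref{e:lambda} gives $|\nabla((\lambda-\lambda_Q)H)|\lesssim S_b\,m^{\alpha-2}$ on the segment from $z$ to $z'$.
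\item Otherwise $|\lambda-\lambda_Q|\lesssim S_b$ at both points, and $H(z)+H(z')\lesssim|z-z'|^{\alpha-1}\lesssim m^{\alpha-2}|z-z'|$.
\end{itemize}
In both cases \eqref{e:compare} follows.

The same two cases show that $|[h]|\lesssim m^{\alpha-2}|z-z'|$ for all $z,z'\in\Omega$. Since $h(z')=0$ for $z'\notin U$, Lemma \ref{l:tree}(i) gives
\begin{equation}\label{e:killing}
\iint_{U\times(\Omega\setminus U)}\frac{h(z)}{|z-z'|^{d+\alpha}}\lesssim1.
\end{equation}

\smallskip\noindent{\bf Step 3: expansion of $w$.}
Put $f_Q=(w-c_Q)\1_{W_Q}$ for $Q\in\sT$, and $g_Q=(c_Q-c_{\wh Q})\1_{T_Q}$ for $Q\in\sT\setminus\{Q_0\}$. On $U$ we have $w=c_{Q_0}+\sum f_Q+\sum g_Q$. By Lemma \ref{l:model},
\[
\langle\jj_Q,f_Q\rangle=0,\qquad\langle\jj_Q,g_Q\rangle=-(c_Q-c_{\wh Q})|Q|.
\]
The required bound $\iint N|[f_Q]|<\infty$ is contained in \eqref{e:in} and \eqref{e:out} below. Summing by parts, we obtain
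\begin{equation}\label{e:expand}
\iint_{U\times U}[h][w]J=c_{Q_0}-\sum_{Q\in\sT}|Q^\circ|c_Q+\mathcal R,
\end{equation}
where $\mathcal R=\sum\langle\jj-\jj_Q,f_Q\rangle+\sum\langle\jj-\jj_Q,g_Q\rangle$.

We show that $|\mathcal R|\lesssim\|b\|\,\|o\|$. If $[f_Q]$ or $[g_Q]$ is non-zero at $(z,z')$, then $Q\in\sP(z,z')$, so \eqref{e:compare} applies. The definition of $o_Q$ gives
\[
|c_Q-c_{\wh Q}|\lesssim o_Q,\qquad\int_{W_Q}|f_Q|^2\lesssim o_Q^2\,\ell(Q)^d.
\]
Hence $\sum|[g_Q]|\lesssim S_o\1_X$. By Lemma \ref{l:tree}(ii), the terms with $g_Q$ contribute at most a multiple of
\[
\iint_XN\,S_bS_o\lesssim\|b\|\,\|o\|.
\]

For $f_Q$, write $\ell=\ell(Q)$. On $W_Q\times W_Q$ we have $S_b=b_Q$. Since $\alpha<2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:in}
\iint_{W_Q\times W_Q}N|[w]|\lesssim\ell^{\alpha-2}\Big(\iint_{W_Q\times W_Q}|z-z'|^{2-d-\alpha}\Big)^{1/2}\ell^{(d-\alpha)/2}o_Q\lesssim o_Q|Q|.
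\end{equation}
These pairs contribute $\lesssim\sum b_Qo_Q|Q|\le\|b\|\,\|o\|$. For the remaining pairs, Lemma \ref{l:aux}(ii) gives
\begin{equation}\label{e:out}
\iint_{W_Q\times(\Omega\setminus W_Q)}N\lesssim|Q|,\qquad\iint_{W_Q\times(\Omega\setminus W_Q)}N|f_Q(z)|^2\lesssim o_Q^2|Q|.
\end{equation}
The sets $W_Q\times(\Omega\setminus W_Q)$ are disjoint subsets of $X$. So these pairs contribute $\lesssim(\iint_XNS_b^2)^{1/2}\|o\|\lesssim\|b\|\,\|o\|$.

\smallskip\noindent{\bf Step 4: absorption.}
Let $I=\iint_{U\times U}(h(z)\wedge h(z'))[w]^2J$. It is finite by (c), \eqref{e:killing} and Step 3. If $Q\notin\partial\sT$, then $h\gtrsim\ell(Q)^{\alpha-1}$ on $V_Q$. The sets $V_Q$ have bounded overlap. Using (a) for these cubes and $o_Q\le C_1$ for the others, we get
\[
\|o\|^2\lesssim I+\sum_{Q\in\partial\sT}|Q|\lesssim I+1.
\]
Now (c), \eqref{e:killing} and \eqref{e:expand} give
\[
\sum_{Q\in\sT}|Q^\circ|c_Q-c_{Q_0}\le C+C(I+1)^{1/2}-I.
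\]
The right side is bounded above independently of $I$.
\end{proof}

\section{Lower bound}\label{s:lb}

\subsection{Some estimates related to Lipschitz graphs}
Let $\psi:\R^n\to\R$ be Lipschitz. Let $\varphi$ be a smooth radial probability density supported in the unit ball, and let $\varkappa=(2+2\,{\rm Lip}\,\psi)^{-1}$. We use the standard flattening map
\begin{equation}\label{e:Phi}
\Phi(z)=\big(\wt z,\ z_d+\psi_{|z_d|}(\wt z)\big),\qquad\psi_t(\wt z)=\int\psi(\wt z-\varkappa ty)\varphi(y)\,dy.
\end{equation}
Since $|\partial_t\psi_t|\le1/2$ and $|\psi_t-\psi|\le t/2$, the map $\Phi$ is bi-Lipschitz on $\R^d$. It sends $\{z_d>0\}$ onto the region above the graph of $\psi$, and its Jacobian is $1\pm\partial_t\psi_t$. The \emph{regularized distance} in that region is defined by $\rho(\Phi(z))=z_d$.

Let $\beta(Q)$ be the supremum of $|\partial_t\psi_t(\wt z)|+t|\nabla_{(\wt z,t)}\nabla\psi_t(\wt z)|$ over $(\wt z,t)\in W_Q^*$ with $t>0$. These derivatives vanish when $\psi$ is affine. Hence
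\[
\beta(Q)\lesssim\ell(Q)^{-d}\inf_{L\text{ affine}}\int_{CQ}|\psi-L|,
\]
and Dorronsoro's theorem \cite{Do} gives
\begin{equation}\label{e:Dor}
\sum_{Q\subset Q_0}\beta(Q)^2|Q|\lesssim|Q_0|.
\end{equation}
Choose a point $z_Q=(\wt z_Q,t_Q)\in W_Q$ with $t_Q>0$. Put $v_Q=\nabla\psi_{t_Q}(\wt z_Q)$, and define the shear $L_Qz=(\wt z,\ z_d+v_Q\cdot\wt z)$.

\begin{lemma}\label{l:flatten}
If $W_P\subset W_Q^*$, then $|v_P-v_Q|\lesssim\beta(Q)$. For any tree, any $z,z'\in U$ and any $Q\in\sP(z,z')$,
\[
|\Phi(z)-\Phi(z')-L_Q(z-z')|\lesssim|z-z'|\,S_\beta(z,z'),\qquad|\det D\Phi(z)-1|\le S_\beta(z,z').
\]
\end{lemma}
\begin{proof}
The first assertion and the bound on the Jacobian follow from the definition of $\beta$.

Let $s=\max\{|z_d|,|z_d'|,|\wt z-\wt z'|\}$. Join $(\wt z,|z_d|)$ to $(\wt z',|z_d'|)$ by the polygon through $(\wt z,s)$ and $(\wt z',s)$. Its length is at most $3|z-z'|$. The largest cube in $\sP(z,z')$ has side at least $s/\sqrt n$. So each point of the polygon lies in $W_P^*$ for some $P\in\sP(z,z')$.

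Summing the first assertion along the path, we find $|\partial_t\psi_t|+|\nabla\psi_t-v_Q|\lesssim S_\beta$ on the polygon. Integrating along it gives the result.
\end{proof}

\subsection{Lower bound for harmonic measure}
Assume {\bf (D)} and {\bf (C)}. We use a system of dyadic cubes on $E$; see \cite{DS,HMM}. These cubes are denoted by $R$. Each has a side $\ell(R)\in2^{\mathbb Z}$ with $\ell(R)<\diam E$ and a center $x_R$. It satisfies $\diam R\lesssim\ell(R)$ and $\sigma(R)\asymp\ell(R)^n$. For a function $u$ on $D$, write $u_R=u(A_{\ell(R)}(x_R))$.

A \emph{regime} is a family of cubes with a largest member, its top, that contains all cubes between any of its members and the top. We need the corona decomposition of David and Semmes \cite{DS}, in the form given in \cite[Lemma 2.2]{HMM}. For any small $\eta_0$ and large $K_1$, the cubes split into bad cubes and disjoint regimes, with the following two properties.
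\begin{itemize}
\item Call a cube \emph{marked} if it is bad or is the top of a regime. For every $R_0$,
\begin{equation}\label{e:pack}
\sum_{R\subset R_0\text{ marked}}\sigma(R)\lesssim\sigma(R_0).
\end{equation}
\item Each regime has a Lipschitz graph $\Gamma$, with constant at most $\eta_0$, such that for every $R$ in the regime,
\begin{equation}\label{e:corona}
\dist(\xi,\Gamma)\le\eta_0\ell(R)\qquad\text{for all }\xi\in\Delta(x_R,K_1\ell(R)).
\end{equation}
\end{itemize}
The constants $\eta_0$ and $K_1$ are fixed in the next proof, depending only on $d$ and $c_0$. We regard each bad cube as a regime with one member and no graph.

\begin{lemma}\label{l:regime}
For every $\eta>0$ there is $c(\eta)>0$ with the following property. Let $\sA$ be a finite family of subcubes of $R_0$ whose union has measure at least $\eta\sigma(R_0)$. Suppose that each of them, or its parent, lies in the regime of $R_0$. If $u\ge0$ is bounded and harmonic in $D$, and $u_R\ge1$ for all $R\in\sA$, then $u_{R_0}\ge c(\eta)$.
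\end{lemma}
\begin{proof}
If $R_0$ is bad, this follows from \eqref{e:Harnack}. Otherwise, by \eqref{e:Harnack}, we may pass to parents and assume that all cubes of $\sA$ lie in the regime of $R_0$. Choose coordinates in which $\Gamma$ is the graph of $\psi$, and let $\Phi$ be as in \eqref{e:Phi}.

\smallskip\noindent{\bf Step 1: the tree.}
For $R\in\sA$, let $Q_R\subset\R^n$ be the dyadic cube of side $\ell(R)$ that contains $\wt x_R$. Losing a constant factor in $\eta$, we may assume that all $Q_R$ lie in one dyadic cube $Q_0$ of side $\ell(R_0)$. Call the maximal cubes among the $Q_R$ \emph{leaves}, and let $\sT$ consist of the cubes between a leaf and $Q_0$.

By \eqref{e:corona}, $x_R$ is within $\eta_0\ell(R)$ of $\Gamma$. So all $R\in\sA$ for which $Q_R$ lies in a given leaf $Q$ are contained in one ball of radius $C\ell(Q)$. Therefore
\begin{equation}\label{e:leaves}
\sum_{Q\text{ leaf}}|Q|\ge\eta'|Q_0|,\qquad\eta'\asymp\eta.
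\end{equation}

\smallskip\noindent{\bf Step 2: the choice of $\Omega$.}
Let $W_Q^{*+}$ and $W_Q^{*-}$ be the upper and lower halves of $W_Q^*$, formed with $\Omega=\{z_d\neq0\}$. Each $Q\in\sT$ contains $\wt x_R$ for some $R\in\sA$ with $\ell(R)\le\ell(Q)$. The ancestor $R^Q$ of $R$ with side $\ell(Q)$ lies in the regime. For $K_1$ large, $\Phi(W_Q^{*\pm})\subset B(x_{R^Q},K_1\ell(Q)/2)$. The points of these sets are at distance at least $\ell(Q)/(400d)$ from $\Gamma$. So, for $\eta_0$ small, \eqref{e:corona} gives
\begin{equation}\label{e:whitney}
\dist(x,E)\asymp\ell(Q)\qquad\text{for }x\in\Phi(W_Q^{*\pm}),\ Q\in\sT.
\end{equation}
Each of the two sets $O^\pm=\bigcup_{Q\in\sT}\Phi(W_Q^{*\pm})$ is connected and misses $E$. So it either lies in $D$ or is disjoint from $D$.

At least one of them lies in $D$. Indeed, let $\ell=\ell(R_0)$. The two connected sets
\[
\{x:\ |\wt x-\wt x_{R_0}|<K_1\ell/4,\ \ 2\eta_0\ell<\pm(x_d-\psi(\wt x))<K_1\ell/4\}
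\]
miss $E$ and meet $O^+$ and $O^-$ respectively. If $\eta_0$ is small compared with $c_0$, one of them also meets $B(A_\ell(x_{R_0}),c_0\ell)\subset D$.

After a reflection we may assume $O^+\subset D$. We take $\Omega=\{z_d\ne0\}$ if $O^-\subset D$, and $\Omega=\{z_d>0\}$ otherwise.

\smallskip\noindent{\bf Step 3: the hypotheses of Proposition \ref{p:key}.}
Let $\eps\in(0,1)$, and put
\[
w=\log(u\circ\Phi+\eps),\qquad\wt J(z,z')=J(\Phi(z),\Phi(z'))\det D\Phi(z)\det D\Phi(z').
\]
We verify (a)--(c) for $\wt J$ and $w$, with $C_1$ independent of $\eps$, $u$ and $\sT$. Condition (a) is clear.

For (b), let $x_Q=\Phi(z_Q)$ and
\[
K_Q(z,z')=a\Big(x_Q,x_Q,\frac{L_Q(z-z')}{|L_Q(z-z')|}\Big)|L_Q(z-z')|^{-d-\alpha}.
\]
This is a model kernel, since $a$ is even in its last variable. Let $a_Q$ be the oscillation of $a$ in its first variable over $\Phi(W_Q^*)$, maximized over the other two variables. Summing along the path in each of the first two variables gives
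\[
|a(\Phi(z),\Phi(z'),e)-a(x_Q,x_Q,e)|\le2S_a(z,z'),\qquad Q\in\sP(z,z').
\]
Together with Lemma \ref{l:flatten} and the Lipschitz dependence of $a$ on $e$, this yields both inequalities in (b), with $\gamma_Q=C(\beta(Q)+a_Q)$.

By \eqref{e:whitney}, there are fixed $M$ and $C$ such that $a_Q\le\osc_M(\xi,s)$ for all $\xi\in R^Q$ and $s\in[C\ell(Q),2C\ell(Q)]$. Each cube on $E$ equals $R^Q$ for boundedly many $Q$. Hence {\bf (C)} and \eqref{e:Dor} give $\|\gamma\|^2\lesssim|Q_0|$.

For (c), we apply Lemma \ref{l:log} to $u+\eps$. By \eqref{e:whitney}, there is a cutoff function supported in $D$ that equals $1$ on $\Phi(V_Q)$, has Lipschitz constant $\lesssim1/\ell(Q)$, and has support of diameter $\lesssim\ell(Q)$. Inserting it in \eqref{e:log2} gives $o_Q\lesssim1$.

Next use \eqref{e:log1} with $V=\Phi(U)$. After the change of variables, its last term is at most a multiple of
\[
\int_Uh(z)\int_{\Phi^{-1}(D)\setminus U}|z-z'|^{-d-\alpha}\,dz'dz.
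\]
If $\Omega=\{z_d\neq0\}$, this has the form required in (c). If $\Omega=\{z_d>0\}$, then $\Phi^{-1}(D)$ misses the mirror image of $U$. Up to a null set, $\Phi^{-1}(D)\setminus U$ is then contained in the union of $\Omega\setminus U$ and its mirror image. Reflecting $z'$ into $\Omega$ does not increase $|z-z'|$, so (c) holds in this case too.

\smallskip\noindent{\bf Step 4: conclusion.}
We have $c_Q\ge\log\eps$ for every $Q\in\sT$. By \eqref{e:whitney} and \eqref{e:Harnack}, $c_Q\ge-C$ for every leaf, and $c_{Q_0}\le\log(Cu_{R_0}+\eps)$. Since $Q^\circ=Q$ for a leaf, \eqref{e:Jensen} and \eqref{e:leaves} give
\[
Cu_{R_0}+\eps\ge c_1\eps^{1-\eta'}.
\]
Choose $\eps$ so small that $c_1\eps^{-\eta'}\ge2$. Then $u_{R_0}\ge\eps/C$.
\end{proof}

\begin{prop}\label{p:prop}
The conclusion of Lemma \ref{l:regime} holds for every finite disjoint family $\sA$ of subcubes of $R_0$ with total measure at least $\eta\sigma(R_0)$.
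\end{prop}
\begin{proof}
For $R\in\sA$, let $\nu(R)$ be the number of marked cubes $R'$ of generation later than $R_0$ that are equal to $R$ or are ancestors of $R$. By \eqref{e:pack}, $\sum_{R\in\sA}\nu(R)\sigma(R)\lesssim\sigma(R_0)$. So the cubes with $\nu(R)\le C/\eta$ have total measure at least $\eta\sigma(R_0)/2$.

It therefore suffices to prove a bound $u_{R_0}\ge c(\eta,j)$ when $\nu\le j$ on $\sA$. We use induction on $j$, for all $\eta$ and $R_0$ at once. For $j=0$ this is Lemma \ref{l:regime}.

For $j\ge1$, consider the maximal marked cubes $R'\subset R_0$ of generation later than $R_0$. Their parents lie in the regime of $R_0$. Call $R'$ \emph{rich} if the cubes of $\sA$ contained in it have total measure at least $\eta\sigma(R')/2$. By the induction hypothesis, $u_{R'}\ge c(\eta/2,j-1)$ for every rich $R'$.

The rich cubes, together with the cubes of $\sA$ that have $\nu=0$, have total measure at least $\eta\sigma(R_0)/2$. Apply Lemma \ref{l:regime} to this family and a constant multiple of $u$.
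\end{proof}

\begin{corollary}\label{c:lower}
For every $\eta>0$ there is $c(\eta)>0$ such that $\omega^{A_r(\xi)}(F)\ge c(\eta)$ whenever $\xi\in E$, $r<\diam E$, and $F\subset\Delta(\xi,r)$ is a Borel set with $\sigma(F)\ge\eta r^n$.
\end{corollary}
\begin{proof}
By outer regularity, it suffices to bound $u=\omega^{\cdot}(O)$ from below, where $O\supset F$ is open in $E$. Choose $R_0$ with $\ell(R_0)\asymp r$ and $\sigma(F\cap R_0)\gtrsim\eta\sigma(R_0)$.

The maximal cubes $R\subset R_0$ with $\Delta(x_R,K_0\ell(R))\subset O$ cover $F\cap R_0$. Finitely many of them cover half of its measure, and $u_R\gtrsim1$ for each of them by Lemma \ref{l:hit}. Now apply Proposition \ref{p:prop} and \eqref{e:Harnack}.
\end{proof}

\section{Proofs of Theorems \ref{t:main}, \ref{t:heat} and \ref{t:decay}}\label{s:proofs}

\noindent{\bf Proof of Theorem \ref{t:main}.}
Let $\delta(x)\ge r$, and let $F\subset\Delta=\Delta(\xi,r)$ satisfy $\sigma(F)\ge\eta\sigma(\Delta)$. We use the notation of Lemma \ref{l:CFMS}. The strong Markov property, Corollary \ref{c:lower} and \eqref{e:Harnack} give
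\begin{equation}\label{e:final}
\omega^x(F)\ge\pi\inf_{y\in B_1}\omega^y(F)\ge c(\eta)\pi\ge c'(\eta)\,\omega^x(\Delta(\xi,2r)).
\end{equation}
Taking $F=\Delta$ proves doubling.

Thus, at scales up to $\delta(x)$, $\omega^x$ is a doubling measure that gives a fixed fraction of the mass of a ball to every subset with a fixed fraction of its $\sigma$-measure. This is the $A_\infty$ condition of Coifman and Fefferman. It is equivalent to \eqref{e:Ainfty}, and it implies a reverse H\"older inequality for the density; see \cite{CF} and \cite[Chapter I]{ST}. Mutual absolute continuity follows by covering $E$ with balls of radius at most $\delta(x)$. \qed

\medskip\noindent{\bf Proof of Corollary \ref{c:Riesz}.}
Take $D=\R^d\setminus E$ and $\sB$ constant. As $|x|\to\infty$, the measures $\omega^x/\omega^x(E)$ converge weakly to the normalized equilibrium measure \cite{Po}. When $\delta(x)\ge\diam E$, Theorem \ref{t:main} holds at all scales with uniform constants. So the densities of these measures are bounded in $L^p(\sigma)$ for some $p>1$, and the convergence holds on every Borel set. Doubling and \eqref{e:Ainfty} pass to the limit. \qed

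\medskip\noindent{\bf Proof of Theorem \ref{t:heat}.}
Theorem \ref{t:main} shows that $k$ is an $A_\infty$ weight; the scales above $\delta(x_0)$ affect only the constants. In particular $\Theta_{2t}\asymp\Theta_t$.

Let $B_0=B(x_0,\delta(x_0)/2)$ and $g=G\1_{B_0}$. For small $r$, the symmetry of $G$, Lemma \ref{l:CFMS}, \eqref{e:final} and \eqref{e:Harnack} give
\[
r^dg(A_r(\xi))\asymp\int_{B_2}g=\int_{B_0}G\1_{B_2}\asymp r^\alpha\omega^{x_0}(\Delta(\xi,r)).
\]
Hence
\begin{equation}\label{e:g}
g(x)\asymp\delta(x)^{\alpha-1}k(x,\delta(x)),\qquad x\in D.
\end{equation}

The rest follows the method of \cite{BGR}. We use the boundary Harnack principle of Cao and Chen \cite{CC}, which holds in arbitrary open sets for processes satisfying \eqref{e:CK}, in the following form. There is $\kappa\in(0,1)$ such that, for $\xi\in E$, small $r$ and $V=D\cap B(\xi,r)$, any two bounded functions $f_1,f_2\ge0$ that vanish on $\Delta(\xi,r)$ and satisfy $f_i=\E_\cdot f_i(\oY_{\tau_V})$ in $V$ obey
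\[
f_1(x)f_2(y)\lesssim f_1(y)f_2(x),\qquad x,y\in D\cap B(\xi,\kappa r).
\]

Let $t$ be small and $r=\eps t^{1/\alpha}$, where $\eps$ is a small constant fixed below. Suppose $\delta(x)<\kappa r$, and let $\xi\in E$ be a point nearest to $x$. Put $B'=B(A_{4r/c_0}(\xi),2r)$, a ball at distance at least $2r$ from $E$. Apply the principle to $g$, to $\P_\cdot(\oY_{\tau_V}\in D)$ and to $\P_\cdot(\oY_{\tau_V}\in B')$, with $y=A_{\kappa r}(\xi)$. With the L\'evy system and \eqref{e:g}, this gives
\begin{equation}\label{e:BHP}
\P_x(\oY_{\tau_V}\in D)\asymp\P_x(\oY_{\tau_V}\in B')\asymp r^{-\alpha}\E_x\tau_V\asymp\frac{g(x)}{g(A_{\kappa r}(\xi))}.
\end{equation}
The constants here do not depend on $\eps$. Since $\sup_z\E_z\tau_V\lesssim\eps^\alpha t$, the Markov property gives $\E_x(\tau_V-t)_+\lesssim\eps^\alpha\E_x\tau_V$. Fix $\eps$ so that $\E_x[\tau_V\wedge t]\ge\frac12\E_x\tau_V$. By \eqref{e:g}, all terms in \eqref{e:BHP} are then comparable to $\Theta_t(x)$.

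\emph{Upper bound.} We have $\P_x(\zeta>t)\le t^{-1}\E_x\tau_V+\P_x(\oY_{\tau_V}\in D)\lesssim\Theta_t(x)$. Hence $p(2t,x,y)\lesssim\Theta_t(x)t^{-d/\alpha}$. If $|x-y|\ge8t^{1/\alpha}$, we decompose at $\tau_V$ according to whether the process lands in $B(y,|x-y|/2)$. The L\'evy system and \eqref{e:CK} give
\[
p(2t,x,y)\lesssim\frac{t\,\P_x(\oY_{\tau_V}\in D)+\E_x\tau_V}{|x-y|^{d+\alpha}}.
\]
So $p(2t,x,y)\lesssim\Theta_t(x)\op(t,x,y)$ for all $y$. This is trivial when $\delta(x)\ge\kappa r$, because then $\Theta_t(x)\asymp1$. By symmetry and the semigroup property,
\[
p(4t,x,y)\lesssim\Theta_t(x)\Theta_t(y)\op(t,x,y).
\]

\emph{Lower bound.} We use the standard interior estimate $p(s,z,z')\gtrsim\op(t,z,z')$, valid for $s\in[t,2t]$ and $\delta(z)\wedge\delta(z')\gtrsim r$. It follows from the near-diagonal bound in balls and one jump, as in \cite[Lemmas 5.1 and 5.2]{CKSV25}. By the L\'evy system and the choice of $\eps$,
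\[
\P_x(\tau_V\le t,\ \oY_{\tau_V}\in B')\gtrsim\Theta_t(x).
\]
Hence $p(2t,x,z)\gtrsim\Theta_t(x)\op(t,x,z)$ whenever $\delta(z)\gtrsim r$. For $\delta(x)\ge\kappa r$ this is the interior estimate itself. Integrating $p(2t,x,z)p(2t,z,y)$ over an interior ball of radius $\asymp r$ at distance $\lesssim r$ from $y$ gives the matching lower bound for $p(4t,x,y)$.

\emph{Other times.} For a fixed small $t_0$ we have shown that $p(t_0,x,y)\asymp g(x)g(y)$. So the semigroup is compact, and its first eigenfunction is comparable to $g$. The semigroup property gives $p(t,x,y)\asymp e^{-\lambda_1t}g(x)g(y)$ for all $t\ge t_0$. Since $\Theta_t\asymp g$ for $t$ in any compact subset of $(0,\infty)$, both estimates follow.

Finally, let $\xi$ be a Lebesgue point of $k$ with $0<k(\xi)<\infty$. Then $k(x,\delta(x))\to k(\xi)$ as $x\to\xi$ non-tangentially. This proves the last assertion. \qed

\medskip\noindent{\bf Proof of Theorem \ref{t:decay}.}
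The kernel \eqref{e:decay} satisfies the assumptions of \cite[Section 4]{CKSV24}; see also \cite[Propositions 2.4--2.6]{CKSV25}. At bounded scales we therefore have the upper bound in \eqref{e:CK}, the near-diagonal lower bound, \eqref{e:exit}, and the continuity and Harnack inequality for bounded harmonic functions. Also $\sB(x,y)\gtrsim1$ when $|x-y|\lesssim\delta(x)\wedge\delta(y)$. These facts are all that was used for \eqref{e:Harnack} and for Lemmas \ref{l:hit} and \ref{l:log}.

Work in a chart in which $D$ is the region above the graph of $\psi$. Take $\Omega=\{z_d>0\}$ and a small cube $Q_0$. Let $\mu_Q$ be the value of $\rho(\Phi(z))/z_d$ at $z_Q$, and let $a_Q$ be the oscillation of this ratio over $W_Q^*$.

In case (b), $a_Q=0$. In case (a), we compare $\delta$ with the distance to a line and obtain
\[
a_Q\lesssim\ell(Q)^{-1}\inf_{L\text{ affine}}\sup_{CQ}|\psi-L|.
\]
Then $\sum_{Q\subset Q_0}a_Q^2|Q|\lesssim|Q_0|$, by Jones' theorem for Lipschitz functions of one variable \cite{Jo}.

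Write $\sB(x,y)=\mathbf F(\rho(x)/|x-y|,\rho(y)/|x-y|)$. The function $\mathbf F$ is bounded, and it is Lipschitz in the logarithms of its arguments. Define
\[
K_Q(z,z')=\mathbf F\Big(\frac{\mu_Qz_d}{|L_Q(z-z')|},\frac{\mu_Qz_d'}{|L_Q(z-z')|}\Big)|L_Q(z-z')|^{-d-\alpha}.
\]
These are model kernels. By Lemma \ref{l:flatten}, they satisfy (b) of Proposition \ref{p:key} for every tree with top $Q_0$, with $\gamma_Q=C(\beta(Q)+a_Q)$. Conditions (a) and (c) are verified as in Lemma \ref{l:regime}. Jumps out of the chart cause no difficulty: their rate is $\lesssim\ell(Q_0)^{-\alpha}$, which is $\lesssim\int_{\Omega\setminus U}|z-z'|^{-d-\alpha}dz'$ for $z\in U$.

Now repeat the proof of Corollary \ref{c:lower}, with graphs over dyadic cubes of $\R^n$ in place of the cubes $R$. The finite family obtained there serves as the set of leaves of a tree, and Step 4 of Lemma \ref{l:regime} replaces Proposition \ref{p:prop}. We conclude that Corollary \ref{c:lower} holds for all small $r$.

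Suppose $\sigma(F)>0$. Applying this at a density point of $F$ gives $\omega^y(F)>0$ for some $y$. By \eqref{e:Harnack}, $\omega^x(F)>0$ for all $x\in D$.

Suppose $\sigma(F)=0$. Applying it to $\Delta(\xi,r)\setminus F$, and using \eqref{e:Harnack}, gives $\omega^y(F)\le1-c$ whenever $\delta(y)$ is small. Let $\tau_j$ be the first time at which $\delta(\oY)\le1/j$. The process does not jump onto the null set $E$, so $\oY_{\tau_j}\in D$ when $\tau_j<\infty$. By quasi-left continuity, $\tau_j\uparrow\zeta$, and $\oY_{\tau_j}\to\oY_\zeta$ on $\{\zeta<\infty\}$. The martingale convergence theorem now shows that $\omega^{\oY_{\tau_j}}(F)\to1$ almost surely on $\{\zeta<\infty,\ \oY_\zeta\in F\}$. This event must therefore be null, that is, $\omega^x(F)=0$. \qed

\section{Auxiliary results}\label{s:aux}

We use the notation of Section \ref{s:flat}.

\begin{lemma}\label{l:aux}
Let $Q$ be a dyadic cube of side $\ell$.

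{\rm(i)} For $0\le\eps<\alpha-1$,
\[
\iint_{T_Q\times(\Omega\setminus T_Q)}N\,m^{-\eps}\lesssim\ell^{n-\eps}.
\]

{\rm(ii)} For every $f\in L^2(W_Q)$,
\[
\iint_{W_Q\times(\Omega\setminus W_Q)}N\,|f(z)|^2\lesssim\ell^n\Big(\ell^{-d}\int_{W_Q}|f|^2+\ell^{\alpha-d}\iint_{W_Q\times W_Q}\frac{[f]^2}{|z-z'|^{d+\alpha}}\Big).
\]
\end{lemma}
\begin{proof}
By scaling, let $\ell=1$.

(i) Put $\tau=2-\alpha+\eps$, so that $\tau<1$, and let $\Sigma=\Omega\cap\partial T_Q$. Use $m^{-\tau}\le|z_d|^{-\tau}+|z_d'|^{-\tau}$, and in each term integrate first in the variable that carries no weight. The integral is then at most a multiple of
\[
\int_\Omega|z_d|^{-\tau}\Big(\dist(z,\Sigma)^{1-\alpha}\wedge\dist(z,\Sigma)^{1-d-\alpha}\Big)dz.
\]
Each face of $\Sigma$ is either perpendicular to $\{z_d=0\}$ or at distance $1$ from it. Since $\tau<1$ and $\alpha-1<1$, the integral converges locally. It converges at infinity because $\alpha>1$.

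(ii) Let $z\in W_Q$. Treating $|z_d'|\ge1/4$ and $|z_d'|<1/4$ separately, we get
\[
\int_{\Omega\setminus W_Q}N(z,z')\,dz'\lesssim\dist(z,\partial W_Q)^{1-\alpha}.
\]
The set $W_Q$ consists of one or two rectangular boxes. Since $\alpha/2>1/2$, the trace theorem bounds the $L^2$ norm of $f$ on every section of such a box parallel to a face by its $H^{\alpha/2}$ norm on the box. As $s^{1-\alpha}$ is integrable on $(0,1)$, the assertion follows.
\end{proof}

\end{document}
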